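\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\caB}{\mathcal B}
\newcommand{\caC}{\mathcal C}
\newcommand{\caD}{\mathcal D}
\newcommand{\caI}{\mathcal I}
\newcommand{\caJ}{\mathcal J}
\newcommand{\caM}{\mathcal M}
\newcommand{\caT}{\mathcal T}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}

\begin{document}

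\title[Superconductivity with short-range pairing]{Superconductivity with short-range pairing and the non-commutative Laplace--Varadhan principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The free energy of a quantum lattice system with a mean-field term in two non-commuting observables is given by a variational principle of Laplace--Varadhan type. Its best known instance is BCS theory, where the optimizers form a circle and gauge symmetry is broken. We prove that in dimension $d\ge3$ the symmetry stays broken when the mean-field term is replaced by an exponentially decaying interaction with a large but fixed decay length. In particular, lattice electrons with any partial band filling and an arbitrarily weak pairing attraction have off-diagonal long-range order below the BCS critical temperature, once the decay length is large enough. The order parameter is asymptotically the one given by the gap equation. The theorem also allows an attractive Hubbard interaction, and it applies to sign-free quantum spin systems. The proof uses neither reflection positivity in space nor a renormalization group.
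\end{abstract}

\maketitle

\section{Introduction}

\subsection{Mean-field free energies}
Add to a local quantum Hamiltonian $H^0_\La$ a polynomial in the spatial means of two local observables $X$ and $Y$. De Roeck, Maes, Neto\v{c}n\'y and Rey-Bellet \cite{DMNR}, building on \cite{PRV,HMOP}, showed that the free energy density is the value of a variational problem over two real numbers, whether or not $X$ and $Y$ commute. This is a non-commutative form of the Laplace--Varadhan lemma.

The central physical example has $P=X+\ii Y$ and the Hamiltonian
\begin{equation}\label{eq:mf}
H^0_\La-g|\La|\,\bar P_\La^*\bar P_\La,\qquad \bar P_\La=\frac1{|\La|}\sum_{x\in\La}P_x,\qquad g>0 .
\end{equation}
For spins, $P$ is a lowering operator and $X,Y$ are the transverse components of the magnetization. For electrons, $P$ removes a Cooper pair and \eqref{eq:mf} is the reduced Hamiltonian of Bardeen, Cooper and Schrieffer \cite{BCS}. When $H^0_\La$ conserves the charge, the variational problem is invariant under rotations of the plane. A circle of optimizers is then read as a spontaneous breaking of gauge symmetry: Bose condensation in the first case, superconductivity in the second.

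\subsection{Kac interactions}
In \eqref{eq:mf} all pairs of sites interact equally, so the coherence of the phase across the sample is put in by hand. To test the prediction one passes to
\begin{equation}\label{eq:kac}
H_\La=H^0_\La-g\sum_{x,y\in\La}J_R(x-y)\,P_x^*P_y,\qquad J_R(x)=R^{-d}J(x/R),
\end{equation}
where $J$ is a probability density, for instance a multiple of $e^{-|x|}$. If $R\to\infty$ after the thermodynamic limit, the free energy density tends to that of \eqref{eq:mf}; see \cite{LP,Lieb66,BPA} for results of this kind.

That convergence says nothing about order at a fixed $R$. It holds just as well in one and two dimensions, where the Mermin--Wagner theorem \cite{MW} forbids order at positive temperature. Turning the phase slowly costs almost no free energy, and estimates with an error proportional to the volume cannot detect the cost.

\subsection{Broken symmetry at fixed range}
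We show that for $d\ge3$ and large fixed $R$ the variational principle does give the true order parameter, up to an error that vanishes as $R\to\infty$. For free electrons, Corollary \ref{cor:bcs} says that in large volumes
\begin{equation}\label{eq:intro}
\frac1{|\La|^2}\sum_{x,y\in\La}\langle c^*_{x\uparrow}c^*_{x\downarrow}c_{y\downarrow}c_{y\uparrow}\rangle
\quad\text{is close to}\quad\frac{\Delta(T)^2}{g^2},
\end{equation}
where $\Delta(T)$ is the BCS gap. Below the BCS critical temperature this is off-diagonal long-range order in the sense of Yang \cite{Yang}.

The proof expands $e^{-\beta H_\La}$ in an imaginary-time window of length $O(R^{-d})$. In that window a region of size $R$ sees many pair jumps, and they almost never share a site. Their arrival and departure points can therefore be rematched without changing the operator they produce. The sum over matchings is a permanent, hence a moment of a complex Gaussian field, and the phases of that field form a classical ferromagnet. All the rest of the quantum system acts on this ferromagnet through a positive definite function of the phases. By Ginibre's inequality such a factor can only increase the order. It remains to know that the jumps are numerous almost everywhere, and this is what the variational principle provides.

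\subsection{Comparison with previous results}
Mean-field transitions have been shown to survive at fixed range in several classical models \cite{LMP,BCC,HJLP}. For lattice fermions with pairing, Bru, de Siqueira Pedra and Rodrigues Alves \cite{BPA} control pressures and equilibrium states in the limit $R\to\infty$.

Most proofs of continuous symmetry breaking in quantum systems rest on reflection positivity in space \cite{DLS}. It gives condensation of hard-core bosons at half filling \cite{KLS}, and Koma \cite{Koma} used it to obtain superconducting order for half-filled fermions with flux $\pi$ per plaquette. Shen and Qiu \cite{SQ} found pairing order in ground states of the attractive Hubbard model on bipartite lattices with unequal sublattices. A recent preprint \cite{OAI} establishes spontaneous magnetization for the isotropic Heisenberg ferromagnet. We know of no earlier proof of superconducting order at positive temperature for electrons with a general Fermi surface and a weak, exponentially decaying attraction.

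Several ingredients are borrowed. The positivity of the fermionic expansion is Lieb's reflection positivity in spin space \cite{Lieb89}. The treatment of the Gaussian field is in the spirit of the random walk representation \cite{BFS}. For the classical ferromagnet we follow Garban and Spencer \cite{GS}, whose method rests on \cite{AMMSS} and on the unpredictable paths of \cite{BPP,HM}. Dario and Garban \cite{DG} proved order for rotators on Bernoulli percolation clusters; we need a variant with dependent defects. The new step is the reduction of the quantum problem to that classical one.

\subsection{Outline}
Section \ref{sec:setup} defines the models and states the known results that we use. Section \ref{sec:result} contains the theorem. Section \ref{sec:cells} localizes the variational principle, and the easy upper bound on the order parameter follows in Section \ref{sec:upper}. The lower bound is proved in Section \ref{sec:lower}, except for two lemmas which occupy Section \ref{sec:bad} and Appendix \ref{app}.

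\section{Setup}\label{sec:setup}

\subsection{Hamiltonian and observables}
Throughout, $\La$ is a cube in $\bbZ^d$ with open boundary conditions. The reference Hamiltonian $H^0_\La$ and the operators $P_x$ are of one of two kinds.

\smallskip
\noindent\textbf{(F) Electrons.} With $c_{x\sigma}$ the annihilation operators of spin-$\frac12$ fermions,
\[
P_x=c_{x\downarrow}c_{x\uparrow},\qquad
H^0_\La=\sum_{x,y\in\La}\sum_{\sigma=\uparrow,\downarrow}h(x-y)\,c^*_{x\sigma}c_{y\sigma}-U\sum_{x\in\La}P_x^*P_x .
\]
Here $U\ge0$, and $h$ is real, even and finitely supported. The chemical potential is contained in $h(0)$.

\smallskip
\noindent\textbf{(S) Sign-free spins.} The one-site space is finite-dimensional, with a fixed orthonormal basis. The $P_x$ are the translates of a one-site matrix with non-negative entries and norm at most one. Further, $H^0_\La=\sum_{A\subset\La}\Phi_A$ for a translation invariant finite-range interaction, and each Hermitian matrix $\Phi_A$ has non-positive off-diagonal entries in the product basis. This includes hard-core bosons with the usual sign of the hopping, any finite-range density interaction and any chemical potential.

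\smallskip
In case (F), all operators to which we assign a support are even. So in both cases operators with disjoint supports commute.

The Hamiltonian $H_\La$ is \eqref{eq:kac}. We assume that $J:\bbR^d\to(0,\infty)$ is even and that, for some $\gamma<\infty$,
\begin{equation}\label{eq:J}
\int J=1,\qquad |\log J(x)-\log J(y)|\le\gamma|x-y| .
\end{equation}
Then $\sum_xJ_R(x)=1+O(1/R)$. We write $\langle\cdot\rangle_{\La,T}$ for the Gibbs state of $H_\La$ at temperature $T=1/\beta$. At $T=0$ this means the limit $T\downarrow0$ at fixed $\La$.

\subsection{The variational principle}
Let $F(H)=-T\log\Tr e^{-\beta H}$. This function of $H$ is concave, increasing and $1$-Lipschitz in operator norm. It is additive over Hamiltonians of disjoint regions. For $u\in\bbC$ put
\[
f_0(T,u)=\lim_{\La\nearrow\bbZ^d}\frac1{|\La|}F\Bigl(H^0_\La-\sum_{x\in\La}(uP_x^*+\bar uP_x)\Bigr).
\]

\begin{theorem}[\cite{DMNR} in case (S); \cite{Bog,BP} in case (F)]\label{thm:mf}
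For $T>0$ and $g>0$,
\begin{equation}\label{eq:var}
\lim_{\La\nearrow\bbZ^d}\frac1{|\La|}F\bigl(H^0_\La-g|\La|\bar P^*_\La\bar P_\La\bigr)
=f(T,g):=\min_{u\in\bbC}\Bigl\{f_0(T,u)+\frac{|u|^2}g\Bigr\}.
\end{equation}
\end{theorem}

In \cite{DMNR} the answer has the form $\min_z\{I_T(z)-g|z|^2\}$, with the Legendre transform $I_T(z)=\sup_u\{2\re\bar uz+f_0(T,u)\}$. Since $-g|z|^2=\min_u\{|u|^2/g-2\re\bar uz\}$, the two forms agree, and their minimizers are related by $u=gz$. We fix $g$ and define the set of mean-field order parameters
\[
\caM_T=\{u/g:\ u\text{ attains the minimum in \eqref{eq:var}}\}.
\]

The finite-volume free energy densities are Lipschitz in $T$, $u$ and $g$, uniformly in $\La$. Hence $f_0$, $f$ and $\caM_T$ are also defined at $T=0$, and both limits above are uniform for bounded $T$ and $u$.

Let $|t|<g$ and let $u_t$ be a minimizer at coupling $g-t$. Using it as a trial value at coupling $g$ gives
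\begin{equation}\label{eq:slope}
f(T,g-t)-f(T,g)\ge\frac{t\,|u_t|^2}{g(g-t)}\ge t\,|u_t/g|^2 .
\end{equation}
The $u_t$ are bounded. By continuity, as $t\to0$ and $T\to T_0$, all limit points of $u_t/g$ lie in $\caM_{T_0}$.

\subsection{Plane rotators}
On a finite graph with couplings $\caJ_{ij}\ge0$, and for an integer vector $q$, let
\[
Z_\caJ(q)=\int e^{\ii q\cdot\theta}\exp\Bigl(\sum_{\{i,j\}}\caJ_{ij}\cos(\theta_i-\theta_j)\Bigr)\prod_i\frac{\dd\theta_i}{2\pi}.
\]
Expanding the exponential shows that $Z_\caJ(q)\ge0$. Write $[\,\cdot\,]_\caJ$ for the associated Gibbs expectation. Ginibre's inequality \cite{Gin} says that $\cos(q\cdot\theta)$ and $\cos(q'\cdot\theta)$ are positively correlated, that is,
\begin{equation}\label{eq:gin}
Z_\caJ(q+q')+Z_\caJ(q-q')\ge2Z_\caJ(q)\,[\cos(q'\cdot\theta)]_\caJ .
\end{equation}
In particular, two-point functions increase with the couplings. The next lemma is proved in Appendix \ref{app}.

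\begin{lemma}\label{lem:xy}
Let $d\ge3$ and $\eta>0$. There are $p>0$, $\caJ_0$ and $L_0$ with the following property. Let $V\subset\bbZ^d$ be a cube of side $L\ge L_0$, and let $\caB\subset V$ be a random set with
\[
\bbP(S\subset\caB)\le p^{|S|}\qquad\text{for all }S\subset V .
\]
Put the coupling $\caJ_0$ on the nearest-neighbour bonds of $V\setminus\caB$, and zero elsewhere. If $v\ne w$ are at distance at least $L^{4/5}$ from the complement of $V$, then $[\cos(\theta_v-\theta_w)]\ge1-\eta$ with probability at least $1-\eta$.
\end{lemma}

\section{Result}\label{sec:result}

\begin{theorem}\label{thm:main}
Let $d\ge3$. Consider \eqref{eq:kac} in case (F) or (S), with $J$ as in \eqref{eq:J}. Let $\caT\subset[0,\infty)$ be compact and let $\mu>0$. There is $R_0$ such that the following holds for each $R\ge R_0$ and all sufficiently large cubes $\La$.
\begin{enumerate}
\item[(i)] If $|z|>\mu$ for all $T\in\caT$ and $z\in\caM_T$, then
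\[
\langle\bar P_\La^*\bar P_\La\rangle_{\La,T}\ge\mu^2\qquad\text{for all }T\in\caT .
\]
\item[(ii)] If $|z|<\mu$ for all $T\in\caT$ and $z\in\caM_T$, then
\[
\langle\bar P_\La^*\bar P_\La\rangle_{\La,T}\le\mu^2\qquad\text{for all }T\in\caT .
\]
\end{enumerate}
\end{theorem}

No smallness or clustering assumption is made on the reference system. For free electrons everything is explicit. Let $\varepsilon(k)=\sum_xh(x)e^{\ii k\cdot x}$. Let $\Delta(T)$ be the positive solution of the gap equation
\begin{equation}\label{eq:gap}
\frac1g=\int_{[-\pi,\pi]^d}\frac{\tanh(E(k)/2T)}{2E(k)}\,\frac{\dd k}{(2\pi)^d},\qquad E(k)=\sqrt{\varepsilon(k)^2+\Delta^2},
\end{equation}
if there is one, and $\Delta(T)=0$ otherwise. If $\varepsilon$ takes both signs, so that the band is partially filled, then $\int\dd k/|\varepsilon|=\infty$. In that case, for every $g>0$ there is $T_c>0$ with $\Delta(T)>0$ exactly for $T<T_c$.

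\begin{corollary}[Superconductivity]\label{cor:bcs}
In case (F) with $U=0$ and $d\ge3$, for every $T_1<\infty$,
\[
\lim_{R\to\infty}\ \limsup_{\La\nearrow\bbZ^d}\ \sup_{0\le T\le T_1}\Bigl|\langle\bar P_\La^*\bar P_\La\rangle_{\La,T}-\frac{\Delta(T)^2}{g^2}\Bigr|=0 .
\]
In particular, if $T_1<T_c$ and $R$ is large enough, there is off-diagonal long-range order at all temperatures $0\le T\le T_1$.
\end{corollary}

\begin{proof}
A Bogoliubov transformation gives
\[
f_0(T,u)=\int\Bigl(\varepsilon(k)-2T\log\bigl(2\cosh(E(k)/2T)\bigr)\Bigr)\frac{\dd k}{(2\pi)^d},
\]
with $\Delta=|u|$ in $E(k)$. The derivative of $f_0+|u|^2/g$ with respect to $|u|^2$ is the left side of \eqref{eq:gap} minus the right side, and it is strictly increasing. So $\caM_T$ is the circle of radius $\Delta(T)/g$, and $\Delta$ is continuous. Cover $[0,T_1]$ by finitely many intervals on which $\Delta$ is nearly constant, and apply Theorem \ref{thm:main} to each.
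\end{proof}

\textbf{Infinite-volume states.}
Assume (i) and $T>0$. A limit point $\omega$ of the spatial averages of the Gibbs states is a translation invariant equilibrium state. For a fixed cube $V$, the operator $\bar P_\La$ is an average of translates of $\bar P_V$, up to $o(1)$. Convexity of $O\mapsto O^*O$ gives $\omega(\bar P_V^*\bar P_V)\ge\mu^2$. As $V\nearrow\bbZ^d$, the left side tends to the mean of $|\omega'(P_0)|^2$ over the ergodic components $\omega'$ of $\omega$. So some ergodic equilibrium state has $|\omega'(P_0)|\ge\mu$. For electrons, and for spins with a conserved charge lowered by $P$, its gauge transforms form a circle of distinct equilibrium states.

\smallskip
\textbf{Restrictions.}
The proof needs the lower bound $J(x)\ge J(0)e^{-\gamma|x|}$ implied by \eqref{eq:J}, so it does not cover compactly supported $J$. It also needs the sign conditions in (F) and (S), which exclude a repulsive Hubbard term. Above $T_c$ we prove that the order parameter tends to zero with $1/R$, not that it vanishes at fixed $R$.

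\smallskip
The hypotheses of (i) and (ii) remain true on a compact neighbourhood of $\caT$ in $[0,\infty)$, and all estimates below are uniform in $T$. It is therefore enough to treat $T>0$, which we do from now on.

\section{Approximation by independent cells}\label{sec:cells}

Let $K$ be a large integer. Starting from a corner of $\La$, divide the lattice into cubes of side $\lfloor R/K\rfloor$, called \emph{cells}, each with $N$ sites. Group the cells into larger cubes, called \emph{blocks}, each made of $M=K^{2d}$ cells. Thus cells are much smaller than $R$ and blocks much larger. We only use the blocks contained in $\La$. Their union is $\La'$, and the set of their cells is $\caI$. For $i\in\caI$ put
\[
Q_i=\bar P_i^*\bar P_i,\qquad\bar P_i=\frac1N\sum_{x\in i}P_x .
\]

\begin{lemma}\label{lem:cells}
Let $\epsilon>0$ and $|t|<g$. If $K$ is large enough, and then $R$ is large enough, we have
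\[
F\Bigl(H_\La+tN\sum_{i\in S}Q_i\Bigr)-F(H_\La)\ge N|S|\bigl(f(T,g-t)-f(T,g)\bigr)-\epsilon NM|\caD|
\]
for all $T\in\caT$, all $\La$, every family $\caD$ of blocks and every set $S$ of cells in these blocks.
\end{lemma}

\begin{proof}
Here $o(1)$ refers to the limit $R\to\infty$ followed by $K\to\infty$. Since $J$ is integrable, the terms of $H_\La$ joining a block $B$ to its complement have total norm $o(1)|B|$. Delete them for all $B\in\caD$, in both Hamiltonians. The free energies split and the contributions from outside $\caD$ cancel. So it suffices to treat $\La=B$.

Delete the terms of $H^0_B$ that join different cells. Replace $J_R(x-y)$ by its value at the difference of the corners of the cells of $x$ and $y$; by \eqref{eq:J} the relative change is $O(1/K)$. Up to $o(1)|B|$ in norm, $H_B$ becomes
\[
\sum_iH^0_i-gN\sum_{i,j}J_{ij}\bar P_i^*\bar P_j .
\]
The matrix $(J_{ij})$ is symmetric with non-negative entries. Its row sums are at most $1+o(1)$, and the sum of all its entries is at least $(1-o(1))M$.

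Now use $\bar P_i^*\bar P_j+\bar P_j^*\bar P_i\le Q_i+Q_j$, and apply Theorem \ref{thm:mf} in each cell:
\[
F\Bigl(H_B+tN\sum_{i\in S}Q_i\Bigr)\ge N|S|f(T,g-t)+N(M-|S|)f(T,g)-o(1)|B| .
\]
For an upper bound on $F(H_B)$, let $u$ be a minimizer in \eqref{eq:var}. Take as trial state the product over cells of the Gibbs states of $H^0_i-N(u\bar P_i^*+\bar u\bar P_i)$. If $z$ is the expectation of $\bar P_i$ in this state, then
\[
\frac{F(H_B)}{|B|}\le f_0(T,u)+2\re\bar uz-g|z|^2+o(1)\le f(T,g)+o(1).
\]
Subtract the two bounds.
\end{proof}

\section{The upper bound}\label{sec:upper}

Assume the hypothesis of (ii). By \eqref{eq:slope} and compactness, there are $s\in(0,g)$ and $\mu'<\mu$ with $f(T,g+s)-f(T,g)\ge-s\mu'^2$ on $\caT$. The Gibbs variational principle gives
\[
F\Bigl(H_\La-sN\sum_{i\in\caI}Q_i\Bigr)-F(H_\La)\le-sN\sum_{i\in\caI}\langle Q_i\rangle_{\La,T}.
\]
By Lemma \ref{lem:cells} with $t=-s$ and $S=\caI$, the average of $\langle Q_i\rangle_{\La,T}$ is at most $\mu'^2+\epsilon/s$. By convexity,
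\[
|\La|\,\bar P_\La^*\bar P_\La\le N\sum_{i\in\caI}Q_i+|\La\setminus\La'| .
\]
Taking $\epsilon$ small proves (ii).

\section{The lower bound}\label{sec:lower}

Assume the hypothesis of (i). By \eqref{eq:slope} and compactness, there are $s\in(0,g)$ and $\mu<\mu_1<\mu_2<\mu_3$ such that
\begin{equation}\label{eq:s}
f(T,g-s)-f(T,g)\ge s\mu_3^2\qquad\text{for all }T\in\caT .
\end{equation}
The remaining parameters are chosen in this order: $\eta$ small, $K$ large, $\kappa$ small, $\la\ge1$ large, $R$ large, $\La$ large. In this section and the next, the constants $C$ and those in $O(\cdot)$ may depend on the parameters chosen before $R$. They never depend on $R$, $\La$ or $T$.

\subsection{A positive expansion in a short time window}
We define a cone $\caC$ of operators and a splitting $H_\La=H^1-W$.

In case (S), $\caC$ consists of the matrices with non-negative entries. After adding constants to the interaction, $-\Phi_A\in\caC$ for all $A$. Take $H^1=0$.

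In case (F), write the Fock space as a tensor product of two spinless Fock spaces, with $c_{x\uparrow}=c_x\otimes1$ and $c_{x\downarrow}=\Pi\otimes c_x$. Here the $c_x$ are real matrices and $\Pi$ is the parity. Then $P_x^*P_y=c_x^*c_y\otimes c_x^*c_y$. Let $\caC$ be the closed convex cone generated by the operators $O\otimes O$ with $O$ real, and let $H^1$ be the quadratic part of $H^0_\La$.

In both cases $\caC$ is closed under products and the trace is non-negative on it. It contains $P_x^*P_y$, $W$ and $e^{-\tau H^1}$. By the Trotter formula it contains $e^{-\tau H_\La}$ for $\tau\ge0$.

We next single out a part of the pair interaction. Call two distinct cells adjacent if their blocks are equal or nearest neighbours. Let $\mathsf A$ be the adjacency matrix on $\caI$; the degrees are at most $D=(2d+1)M$. For $0<\kappa D\le\frac12$ put
\[
G=(1-\kappa\mathsf A)^{-1}.
\]
The entries of $G$ are positive, $G_{ii}\ge1$, and the row sums are at most $2$. If $i,j$ are at graph distance $k$, then $G_{ij}\le2(\kappa D)^k$. For $x\in i$ and $y\in j$ we also have $|x-y|\le dKR(k+1)$, and so $R^dJ_R(x-y)\ge J(0)e^{-\gamma dK(k+1)}$. We require $\kappa D\le e^{-\gamma dK}$. Then $G_{ij}\le C_KR^dJ_R(x-y)$, with $C_K=2e^{\gamma dK}/J(0)$. Define
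\begin{equation}\label{eq:v}
\delta=\frac{2\la C_KR^d}{gN^2}=O(R^{-d}),\qquad
v_{xy}=\frac{\la\,G_{ij}}{\delta N^2}\le\frac g2J_R(x-y)\qquad(x\in i,\ y\in j).
\end{equation}
For an operator $O$ and $0\le\tau\le\delta$, write $O^\tau=e^{-\tau H^1}Oe^{\tau H^1}$.

\begin{lemma}\label{lem:dec}
For $R$ large and $0\le\tau\le\delta$ there is a finite decomposition
\begin{equation}\label{eq:dec}
e^{\tau H^1}We^{-\tau H^1}=\sum_{x,y\in\La'}v_{xy}P_x^*P_y+\sum_\alpha O_\alpha(\tau),\qquad O_\alpha(\tau)\in\caC .
\end{equation}
Each $O_\alpha(\tau)$ is supported in a $\tau$-independent set $\operatorname{supp}\alpha$ of at most $k_0$ sites, where $k_0\ge2$ depends only on the model. Moreover
\[
\|(P_x^*P_y)^\tau\|\le2,\qquad\sup_x\sum_{\alpha:\,x\in\operatorname{supp}\alpha}\|O_\alpha(\tau)^\tau\|\le C .
\]
\end{lemma}

\begin{proof}
Case (S) is immediate from \eqref{eq:v}. In case (F), for $\bx=(x,x')\in\La^2$ let
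\[
L_\bx=c_x^*c_{x'},\qquad w_\bx=gJ_R(x-x')+U\,1_{x=x'},
\]
so that $W=\sum_\bx w_\bx L_\bx\otimes L_\bx$. Regard $w$ as a diagonal matrix. Commutation with the spinless hopping Hamiltonian acts on the $L_\bx$ by a real matrix $\Theta$ with bounded entries and finite range. So the left side of \eqref{eq:dec} equals
\[
\sum_{\bx,\by}\sqrt{w_\bx w_\by}\,(1+E)_{\bx\by}\,L_\bx\otimes L_\by,\qquad
1+E=e^{\tau\tilde\Theta}e^{\tau\tilde\Theta^{\mathsf T}},\qquad\tilde\Theta=w^{-1/2}\Theta w^{1/2}.
\]
By \eqref{eq:J}, $w_\by/w_\bx\le CR^d$ when $|\bx-\by|$ is bounded. The entries of $\tau\tilde\Theta$ are therefore $O(R^{-d/2})$. The norm $\sup_\bx\sum_\by|E_{\bx\by}|e^{|\bx-\by|}$ is submultiplicative, so for the symmetric matrix $E$ it is at most $\frac12$ when $R$ is large. Completing squares, we rewrite the sum as
\[
\sum_\bx d_\bx w_\bx L_\bx\otimes L_\bx+\sum_{\{\bx,\by\},\,\bx\ne\by}|E_{\bx\by}|\bigl(\sqrt{w_\bx}L_\bx\pm\sqrt{w_\by}L_\by\bigr)^{\otimes2}.
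\]
The sign is that of $E_{\bx\by}$, and $d_\bx=1+E_{\bx\bx}-\sum_{\by\ne\bx}|E_{\bx\by}|$ lies in $[\frac12,\frac32]$. By \eqref{eq:v} we can take $v_{xy}P_x^*P_y$ out of the first sum and leave non-negative coefficients. All remaining terms lie in $\caC$ and involve at most four sites.

Each $c_{x\sigma}^\tau$ and $(c^*_{x\sigma})^\tau$ has norm $1+O(\delta)$, so $\|(L_\bx\otimes L_\by)^\tau\|\le2$. The terms involving a given site $x$ thus contribute at most
\[
C\sum_{\bx\ni x}\Bigl(w_\bx+\sum_\by|E_{\bx\by}|w_\by\Bigr)\le C\sum_\by w_\by\,e^{-\dist(x,\by)}\le C .
\]
Here $\dist(x,\by)$ is the distance from $x$ to the nearer site of $\by$.
\end{proof}

An \emph{event} is one of the terms on the right of \eqref{eq:dec}, together with a time $\tau\in[0,\delta]$. The events $v_{xy}P_x^*P_y$ are called \emph{jumps}, with head $x$, tail $y$ and support $\{x,y\}$. For a finite set $\xi$ of events, let $O(\xi)$ be the product of their operators, with later times to the left. Take $R$ so large that $\delta\le\beta$, and put $\Omega=e^{-(\beta-\delta)H_\La}e^{-\delta H^1}\in\caC$. The Dyson series reads
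\begin{equation}\label{eq:dyson}
e^{-\beta H_\La}=\int\Omega\,O(\xi)\,\dd\xi,
\end{equation}
where $\dd\xi$ sums over the terms and integrates over the ordered times. With $Z=\Tr e^{-\beta H_\La}$, it follows that
\[
\bbP(\dd\xi)=Z^{-1}\Tr\bigl(\Omega\,O(\xi)\bigr)\,\dd\xi
\]
is a probability measure.

Consider events with operators $O_1,\dots,O_k$ at times $\tau_1<\dots<\tau_k$. Summing over all other events, we find that their correlation function (factorial moment density) is
\begin{equation}\label{eq:corr}
Z^{-1}\Tr\bigl(e^{-(\beta-\tau_k)H_\La}O_k^{\tau_k}\cdots e^{-(\tau_2-\tau_1)H_\La}O_1^{\tau_1}e^{-\tau_1H_\La}\bigr)\le\prod_{l=1}^k\|O_l^{\tau_l}\| .
\end{equation}
The bound is H\"older's inequality for Schatten norms.

\subsection{Reduction to plane rotators}
A jump is \emph{free} if its head and tail are distinct and neither lies in the support of another event of $\xi$. A configuration $\xi$ is specified by the following data:
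\begin{itemize}
\item a configuration $\xi_0$ without free jumps;
\item disjoint sets $X,Y\subset\La'$ of equal size that avoid the supports of the events of $\xi_0$, namely the heads and tails of the free jumps;
\item a matching of $X$ with $Y$, and a time for each matched pair.
\end{itemize}
The operator $O(\xi)=O(\xi_0)\prod_{x\in X}P_x^*\prod_{y\in Y}P_y$ does not depend on the matching or on these times.

Let $a_i=|X\cap i|$ and $b_i=|Y\cap i|$. Let $\Psi(a,b)$ be the permanent of the matrix obtained from $G$ by repeating row $i$ exactly $a_i$ times and column $j$ exactly $b_j$ times. It is positive. By \eqref{eq:v}, summing over matchings and times gives $(\xi_0,X,Y)$ the weight
\begin{equation}\label{eq:weight}
Z^{-1}\Bigl(\frac\la{N^2}\Bigr)^{|X|}\Psi(a,b)\,\Tr\Bigl(\Omega\,O(\xi_0)\prod_{x\in X}P_x^*\prod_{y\in Y}P_y\Bigr).
\end{equation}

By Wick's rule, $\Psi(a,b)$ is the expectation of $\prod_i\phi_i^{a_i}\bar\phi_i^{\,b_i}$ for the complex Gaussian field with covariance $G$. In polar coordinates $\phi_i=r_ie^{\ii\theta_i}$ this says
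\begin{equation}\label{eq:polar}
\Psi(a,b)\det G=\int Z_r(a-b)\prod_ir_i^{a_i+b_i}e^{-r_i^2}\,\dd(r_i^2).
\end{equation}
Here $Z_r$, and below $[\,\cdot\,]_r$, refer to the rotators on $\caI$ with couplings $2\kappa r_ir_j$ between adjacent cells. We enlarge the probability space: given $\xi$, draw $r$ with density proportional to the integrand in \eqref{eq:polar}. Put $m_i=\min(a_i,b_i)$.

\begin{lemma}\label{lem:key}
We have $\langle P_x^*P_y\rangle_{\La,T}\ge0$ for all $x,y$. For distinct cells $i,j$,
\[
\langle\bar P_i^*\bar P_j\rangle_{\La,T}\ge\frac1\la\,\bbE\Bigl(\frac{m_im_j}{r_ir_j}\,[\cos(\theta_i-\theta_j)]_r\Bigr).
\]
\end{lemma}

\begin{proof}
Insert \eqref{eq:dyson} in $\Tr(e^{-\beta H_\La}P_x^*P_y)$. Every term is non-negative, which gives the first claim.

For $x\in i$ and $y\in j$, keep only the configurations whose events avoid $x$ and $y$. Adjoin $x$ to the set of free heads and $y$ to the set of free tails. We obtain each triple $(\xi_0,X,Y)$ with $x\in X$ and $y\in Y$ exactly once. It carries the weight \eqref{eq:weight}, except that one factor $\la/N^2$ is missing and $\Psi(a,b)$ is replaced by $\Psi(a-1_i,b-1_j)$. Averaging over $x$ and $y$ gives
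\[
\langle\bar P_i^*\bar P_j\rangle_{\La,T}\ge\frac1\la\,\bbE\Bigl(a_ib_j\,\frac{\Psi(a-1_i,b-1_j)}{\Psi(a,b)}\Bigr).
\]
The left side is real, hence symmetric in $i,j$. Average this inequality with the one in which $i$ and $j$ are exchanged, and bound $a_ib_j$ and $a_jb_i$ below by $m_im_j$. When $m_im_j>0$, the sum of the two numerators is given by \eqref{eq:polar} with $Z_r(a-b)$ replaced by
\[
\frac{Z_r(a-b-1_i+1_j)+Z_r(a-b+1_i-1_j)}{r_ir_j}.
\]
By \eqref{eq:gin} this is at least $2Z_r(a-b)[\cos(\theta_i-\theta_j)]_r/(r_ir_j)$.
\end{proof}

To control $r$, expand $\exp(\kappa\sum_{i,j}\mathsf A_{ij}\phi_i\bar\phi_j)$ in \eqref{eq:polar}, and let $n_{ij}$ be the power of $\phi_i\bar\phi_j$. Put $n_i^+=\sum_jn_{ij}$ and $n_i^-=\sum_jn_{ji}$. The phase integral imposes
\[
a_i+n_i^+=b_i+n_i^-=:k_i,\qquad\text{so that}\qquad m_i\le k_i\le m_i+n_i^++n_i^- .
\]
All terms are non-negative, so we can include $n$ among the random variables. Given $\xi$ and $n$, the $r_i^2$ are independent Gamma variables with mean and variance $k_i+1$.

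The conditional mean of $\sum n_{ij}$ given $\xi$ is $\kappa\partial_\kappa\log(\Psi(a,b)\det G)$. The term $\kappa\partial_\kappa\log\Psi$ is the mean, over the matching, of the sum of $\kappa\partial_\kappa\log G_{ij}$ over the free jumps, where $i,j$ are the cells of the head and the tail. By \eqref{eq:corr}, the expected number of jumps with head in $i$ and tail in $j$ is at most $2\la G_{ij}$. The row sums of $\kappa\partial_\kappa G=\kappa\mathsf AG^2$ are at most $4\kappa D$, and $\kappa\partial_\kappa\log\det G=\Tr\kappa\mathsf AG\le2\kappa D|\caI|$. Therefore
\begin{equation}\label{eq:n}
\frac1{|\caI|}\sum_i\bbE(n_i^++n_i^-)\le20\,\la\kappa D .
\end{equation}

\subsection{Bad blocks are rare}
Let $\nu_i$ be the number of jumps with both head and tail in the cell $i$. Call a block \emph{bad} if at least one of the following holds.
\begin{enumerate}
\item[(B1)] More than $\eta M$ of its cells have $\nu_i<\la\mu_1^2$.
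\item[(B2)] Some jump with head and tail in the block is not free.
\item[(B3)] One of its cells has $m_i\ge\la\mu_1^2$ and $r_i^2<\la\mu_1^2/2$.
\end{enumerate}
Call a cell \emph{good} if $m_i\ge\la\mu_1^2$ and $r_i^2\ge\la\mu_1^2/2$. In a block that is not bad we have $m_i\ge\nu_i$, so at least $(1-\eta)M$ of its cells are good.

\begin{lemma}\label{lem:bad}
Fix $\eta\in(0,1)$, take $K$ large enough, and take $\kappa$ as above. For every $p>0$, if $\la$ and then $R$ are large enough,
\[
\bbP(\text{all blocks of }\caD\text{ are bad})\le p^{|\caD|}
\]
for every family $\caD$ of blocks, uniformly in $\La$ and $T\in\caT$.
\end{lemma}

The proof is in Section \ref{sec:bad}.

\subsection{From the rotators to the lower bound}
Fix a small $\eta$, and let $p\le\eta$ and $\caJ_0$ be as in Lemma \ref{lem:xy}. Take $K$ as in Lemma \ref{lem:bad}, and require also $\kappa D\le\eta^2$. Take $\la$ so large that Lemma \ref{lem:bad} applies and
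\[
\kappa\la\mu_1^2\ge\caJ_0,\qquad\la\ge1/\eta,\qquad\la\mu_1^2\ge\eta^{-3}.
\]
Choose two cells $i,j$ uniformly in $\caI$, independently of each other and of everything else.

The cell $i$ is good with probability at least $1-2\eta$. By \eqref{eq:n}, the event $n_i^++n_i^->\eta\la$ has probability at most $20\eta$. By Chebyshev's inequality, the event that $k_i\ge\la\mu_1^2$ and $r_i^2>(1+\eta)(k_i+1)$ has probability at most $\eta$. So with probability at least $1-23\eta$ the cell $i$ is good and
\begin{equation}\label{eq:amp}
\frac{m_i^2}{r_i^2}\ge\frac{m_i^2}{(1+\eta)(m_i+2\eta\la)}\ge\la\,\frac{\mu_1^2-2\eta}{1+\eta}.
\end{equation}
The same holds for $j$.

Suppose that $i$ and $j$ are good and lie in distinct blocks that are not bad. Select one good cell in every block that is not bad, with $i$ and $j$ among those selected. The couplings between selected cells of neighbouring blocks are at least $\kappa\la\mu_1^2\ge\caJ_0$. By monotonicity, $[\cos(\theta_i-\theta_j)]_r$ is at least the two-point function of Lemma \ref{lem:xy} on the lattice of blocks, with $\caB$ the set of bad blocks.

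For large $\La$, the blocks of $i$ and $j$ are distinct and as far from the boundary as that lemma requires, with probability at least $1-\eta$. Hence, with probability at least $1-2\eta$, they are also not bad and their two-point function is at least $1-\eta$. The integrand in Lemma \ref{lem:key} is non-negative, so
\[
\frac1{|\caI|^2}\sum_{i,j\in\caI}\langle\bar P_i^*\bar P_j\rangle_{\La,T}\ge(1-48\eta)(1-\eta)\,\frac{\mu_1^2-2\eta}{1+\eta}.
\]
The right side exceeds $\mu^2$ when $\eta$ is small. Since $|\La'|/|\La|\to1$, this proves Theorem \ref{thm:main}(i).

\section{Proof of Lemma \ref{lem:bad}}\label{sec:bad}

If all blocks of $\caD$ are bad, then at least a third of them satisfy the same condition (B1), (B2) or (B3). There are at most $3\cdot2^{|\caD|}$ ways to choose that condition and that subfamily. As $p$ is arbitrary, it suffices to prove the bound for each condition separately.

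\medskip
\noindent\textbf{Amplitude estimate (B3).}
Given $\xi$ and $n$, the $r_i^2$ are independent Gamma variables. If $m_i\ge\la\mu_1^2$, the mean of $r_i^2$ is at least $\la\mu_1^2$, and $r_i^2<\la\mu_1^2/2$ has probability at most $4/(\la\mu_1^2)$. So the blocks satisfy (B3) independently, each with conditional probability at most $4M/(\la\mu_1^2)$. This is below $p$ for large $\la$.

\medskip
\noindent\textbf{Collision estimate (B2).}
A block $B$ satisfying (B2) has a \emph{witness}. This is either a jump in $B$ whose head equals its tail, or a jump with both ends in $B$ together with another event sharing a site with it. Sum the right side of \eqref{eq:corr} over the possible witnesses for $B$ and integrate over their times. By Lemma \ref{lem:dec} the result is at most
\[
\epsilon_R:=\sum_{x\in B}2\delta v_{xx}+\sum_{x,y\in B}2\delta v_{xy}\cdot C\delta\le C\Bigl(\frac1N+\delta\Bigr),
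\]
which tends to zero as $R\to\infty$.

Each event of a witness for $B$ has a site in $B$. So an event occurs in witnesses for at most $k_0$ blocks. If all blocks of $\caD$ satisfy (B2), we can therefore choose at least $|\caD|/2k_0$ of them with disjoint witnesses. By \eqref{eq:corr}, the probability is at most $2^{|\caD|}\epsilon_R^{|\caD|/2k_0}$. This is below $p^{|\caD|}$ for large $R$.

\medskip
\noindent\textbf{Free energy estimate (B1).}
Fix $K$ so that Lemma \ref{lem:cells} holds with $t=s$ and $\epsilon=s\eta(\mu_3^2-\mu_2^2)$. Let $S$ be a set of at least $\eta M|\caD|$ cells in the blocks of $\caD$, and put $Q_S=\sum_{i\in S}Q_i$. By \eqref{eq:s},
\[
F(H_\La+sNQ_S)-F(H_\La)\ge sN\mu_2^2|S| .
\]
Concavity of $F$ carries this to smaller couplings:
\begin{equation}\label{eq:concave}
F(H_\La+\sigma Q_S)-F(H_\La)\ge\sigma\mu_2^2|S|\qquad(0\le\sigma\le sN).
\end{equation}

Fix $t>0$ and let $A=\la(1-e^{-t})Q_S$. We claim that, for $R$ large,
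\begin{equation}\label{eq:laplace}
\bbE\exp\Bigl(-t\sum_{i\in S}\nu_i\Bigr)\le\exp\Bigl(-\la(1-e^{-t})\mu_2^2|S|+|S|\Bigr).
\end{equation}
The jumps inside the cell $i$ contribute $\la G_{ii}Q_i/\delta$ to \eqref{eq:dec}. The left side of \eqref{eq:laplace} multiplies the weight of each of them by $e^{-t}$. Since $G_{ii}\ge1$ and all weights are non-negative, we get an upper bound by subtracting only $A/\delta$ from \eqref{eq:dec}. Leaving the interaction picture, we find that the left side is at most $Z^{-1}\Tr\mathcal U(\beta)$, where
\[
\mathcal U'(\tau)=-\bigl(H_\La+\delta^{-1}1_{\tau\le\delta}A^\tau\bigr)\mathcal U(\tau),\qquad\mathcal U(0)=1 .
\]

For any evolution $\mathcal U'=-\mathcal K\,\mathcal U$ with $\mathcal U(0)=1$ and piecewise continuous $\mathcal K$, one has
\begin{equation}\label{eq:holder}
|\Tr\mathcal U(\beta)|\le\exp\Bigl(-\int_0^\beta F(\re\mathcal K(\tau))\,\dd\tau\Bigr),\qquad\re\mathcal K=\tfrac12(\mathcal K+\mathcal K^*).
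\end{equation}
To see this, use the Trotter formula with factors $e^{-(\beta/k)\re\mathcal K}$ and unitaries, and apply H\"older's inequality with exponent $k$.

Before using \eqref{eq:holder} we spread the perturbation over a time of order one. Let $\tau_0=1/(1+\max\caT)$, so that $\delta\le\tau_0\le\beta$ for large $R$. Let $\chi(0)=0$ and $\chi'=\delta^{-1}1_{\tau\le\delta}-\tau_0^{-1}1_{\tau\le\tau_0}$. Then $0\le\chi\le1$, and $\chi=0$ on $[\tau_0,\beta]$. The evolution $e^{\chi A}\mathcal U$ has the same end points as $\mathcal U$, and its generator is
\[
\mathcal K=e^{\chi\ad_A}H_\La+\tau_0^{-1}1_{\tau\le\tau_0}A+\delta^{-1}1_{\tau\le\delta}\,e^{\chi\ad_A}(A^\tau-A),
\]
where $\ad_A=[A,\cdot\,]$.

If $O$ is supported on $k$ sites, then $[A,O]$ is a sum of operators supported on at most $k+1$ sites, with total norm at most $4k\la\|O\|/N$. Hence
\[
\|\ad_A^lO\|\le(4\la/N)^l\,k(k+1)\cdots(k+l-1)\,\|O\| .
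\]
Only the even powers of $\ad_A$ contribute to the real part of $e^{\chi\ad_A}H_\La$. The terms of $H_\La$ that meet the cells of $S$ have total norm $O(N|S|)$. Therefore
\[
\|\re e^{\chi\ad_A}H_\La-H_\La\|\le C|S|/N .
\]
Next, $A^\tau=A$ in case (S). In case (F), $A^\tau-A$ is a sum of quartic monomials of total norm $O(\delta|S|)$, because $c_{x\sigma}^\tau-c_{x\sigma}$ has coefficients of $\ell^1$-norm $O(\delta)$. So the last term of $\mathcal K$ has time-integrated norm $O(\delta|S|)$.

Since $\mathcal K=H_\La$ for $\tau>\tau_0$, inequality \eqref{eq:holder} now gives
\[
\log\bigl(Z^{-1}\Tr\mathcal U(\beta)\bigr)\le-\tau_0\bigl(F(H_\La+A/\tau_0)-F(H_\La)\bigr)+C\Bigl(\frac1N+\delta\Bigr)|S| .
\]
For large $R$ we have $\la/\tau_0\le sN$, and \eqref{eq:laplace} follows from \eqref{eq:concave}.

Finally, fix $t$ so small that $\vartheta=(1-e^{-t})\mu_2^2-t\mu_1^2>0$. By Markov's inequality and \eqref{eq:laplace},
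\[
\bbP(\nu_i<\la\mu_1^2\text{ for all }i\in S)\le e^{(1-\vartheta\la)|S|}.
\]
If all blocks of $\caD$ satisfy (B1), this event occurs for one of at most $2^{M|\caD|}$ sets $S$ with $|S|\ge\eta M|\caD|$. For large $\la$ the total probability is at most $(2^Me^{(1-\vartheta\la)\eta M})^{|\caD|}\le p^{|\caD|}$. This completes the proof. \qed

\appendix

\section{Proof of Lemma \ref{lem:xy}}\label{app}

In this appendix, constants depend only on $d$.

\medskip
\noindent\textbf{A bound in terms of paths.}
This step is the argument of \cite{GS}. Consider rotators with coupling $\caJ_0$ on a finite graph. Let $\Gamma,\Gamma'$ be independent copies of a random self-avoiding path from $v$ to $w$, with expectation $\mathbf E$, and let $|\Gamma\cap\Gamma'|$ count their common vertices. Let $\varrho$ be the mean of $\cos\omega$ under the density proportional to $e^{\caJ_0\cos\omega}$ on the circle. Then $\alpha=-2\log\varrho$ tends to zero as $\caJ_0\to\infty$. We claim that
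\begin{equation}\label{eq:paths}
[\cos(\theta_v-\theta_w)]\ge\bigl(\mathbf E\,e^{\alpha|\Gamma\cap\Gamma'|}\bigr)^{-1/2}.
\end{equation}

Give the bonds independent phases $\omega_{xy}=-\omega_{yx}$ with that density, and let $\bbE_\omega$ be their expectation. Put
\[
\varphi(\omega)=\mathbf E\prod_{(x,y)\in\Gamma}\varrho^{-1}e^{\ii\omega_{xy}} .
\]
Then $\bbE_\omega\varphi=1$ and $\bbE_\omega|\varphi|^2\le\mathbf E\,e^{\alpha|\Gamma\cap\Gamma'|}$. Let $[\,\cdot\,]^\omega$ be the Gibbs expectation with weights $\exp(\caJ_0\cos(\omega_{xy}+\theta_y-\theta_x))$, and let $Z^\omega$ be its partition function. Substitute $\omega_{xy}+\theta_y-\theta_x$ for $\omega_{xy}$ in $\bbE_\omega\varphi$, and average over $\theta$. With a normalization constant $c$, this gives
\[
1=c\int\varphi(\omega)\,Z^\omega\,[e^{\ii(\theta_w-\theta_v)}]^\omega\,\dd\omega .
\]
The same substitution gives $\bbE_\omega|\varphi|=c\int|\varphi|Z^\omega\dd\omega$. The inequality of Messager, Miracle-Sole and Pfister \cite{MMP} states that
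\[
\bigl|[e^{\ii(\theta_w-\theta_v)}]^\omega\bigr|\le[\cos(\theta_v-\theta_w)]\qquad\text{for all }\omega .
\]
So $1\le[\cos(\theta_v-\theta_w)]\,\bbE_\omega|\varphi|$, and \eqref{eq:paths} follows by Cauchy--Schwarz.

\medskip
\noindent\textbf{Unpredictable curves.}
We use a variant of the constructions in \cite{BPP,HM}. Let $\ell=|w-v|$. Since $d\ge3$, there is a two-dimensional plane orthogonal to $w-v$. Let $\xi_{k,l}$ be independent and uniform in its unit disc, and put
\[
\zeta(t)=v+t\,\frac{w-v}\ell+\sum_{k,l}\xi_{k,l}\,2^{3k/4}\bigl(1-|2^{-k}t-l|\bigr)_+,\qquad0\le t\le\ell .
\]
The sum is over integers $k\ge0$ and $l$ with $[(l-1)2^k,(l+1)2^k]\subset[0,\ell]$. The curve $\zeta$ joins $v$ to $w$, is $C$-Lipschitz, and stays within $C\ell^{3/4}$ of the segment $[v,w]$.

Let $\mathcal F_s$ be generated by the coefficients of the tent functions that start before time $s$; it determines $\zeta$ on $[0,s]$. Let $t\ge s$ and $u=\min(t-s,\ell-t)$. If $u\ge2$, choose $k$ with $2^{k+1}\le u<2^{k+2}$. The tent of scale $k$ centred nearest to $t$ is supported in $[s,\ell]$ and has height at least $2^{3k/4}/2$ at $t$. Integrating over its coefficient, we get for every point $z$
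\[
\mathbf E\bigl(e^{-|\zeta(t)-z|}\bigm|\mathcal F_s\bigr)\le C(1+u)^{-3/2}.
\]
This is trivially true for $u<2$ as well. The sum of the right side over the integers $t\in[s,\ell]$ is at most a constant $C_1$. For an independent copy $\zeta'$, put
\[
\Sigma=\sum_{t\in\bbZ\cap[0,\ell]}e^{-|\zeta(t)-\zeta'(t)|}.
\]
Ordering the times and conditioning successively gives $\mathbf E\Sigma^k\le k!\,C_1^k$. Hence
\begin{equation}\label{eq:khas}
\mathbf E\,e^{\epsilon\Sigma}\le(1-C_1\epsilon)^{-1}\qquad(0\le\epsilon<1/C_1).
\end{equation}

\medskip
\noindent\textbf{Detours.}
Call the components of $\caB$ under sup-distance one \emph{clusters}. Let $\mathcal N$ be the event that no cluster contains or surrounds $v$ or $w$, and that no cluster has more than $L^{1/2}$ sites. At most $C^k$ connected sets of size $k$ contain a given site, so $\bbP(\mathcal N)\to1$ as $p\to0$ and $L\to\infty$.

On $\mathcal N$, follow a nearest-neighbour path from $v$ to $w$ that stays within distance $C$ of $\zeta$. When it first hits a cluster, replace the part up to its last visit to that cluster by a path in the exterior boundary of the cluster. By exterior boundary we mean the sites at sup-distance one from the cluster that are joined to infinity by a nearest-neighbour path avoiding it. This set is nearest-neighbour connected \cite{Timar} and disjoint from $\caB$. Continue in this way and erase loops. For large $L$ the result is a self-avoiding path $\Gamma$ in $V\setminus\caB$. Construct $\Gamma'$ from $\zeta'$ in the same way.

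Call the components of $\caB$ under sup-distance at most two \emph{groups}. A common site of $\Gamma$ and $\Gamma'$ is either within distance $C$ of both curves, or adjacent to a group that comes within distance $C$ of both curves. There are at most $C\Sigma$ sites of the first kind. So
\[
|\Gamma\cap\Gamma'|\le C\Sigma+3^d\sum_S|S|,
\]
where $S$ runs over the groups that come close to both curves.

Let $3^d\alpha\le1$, and fix the curves. Sum over the possible families of such groups, which are disjoint, and use the hypothesis on $\caB$:
\[
\bbE\exp\Bigl(3^d\alpha\sum_S|S|\Bigr)\le\exp\Bigl(\sum_{S'}(ep)^{|S'|}\Bigr).
\]
Now $S'$ runs over all sets that are connected under sup-distance at most two and come close to both curves. Such a set of size $k$ has a point within distance $C$ of $\zeta(t)$, for an integer $t$ with $|\zeta(t)-\zeta'(t)|\le Ck$. For given $t$ and $k$ there are at most $C^k$ of them. So for small $p$ the last sum is at most $\sqrt p\,\Sigma$. By \eqref{eq:khas},
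\[
\bbE\Bigl(1_{\mathcal N}\bigl(\mathbf E\,e^{\alpha|\Gamma\cap\Gamma'|}-1\bigr)\Bigr)\le\bigl(1-C_1(C\alpha+\sqrt p)\bigr)^{-1}-\bbP(\mathcal N).
\]
The integrand is non-negative, and the right side tends to zero as $p\to0$, $\caJ_0\to\infty$ and $L\to\infty$. Markov's inequality and \eqref{eq:paths} finish the proof. \qed

\end{document}
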